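# Motives of type $E_6$ and $F_4$ over the rational numbers

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every number field $F$, every $F$-group $G$ of type $E_6$ or $F_4$, and every prime $\ell$, we construct Galois representations with Zariski-dense image in ${}^LG(\overline{\mathbb Q}_\ell)$. They are cut out by algebraic correspondences from the $H^2$ of explicit surfaces over $F$. We also obtain a single motive over $\mathbb Q$ whose $\ell$-adic monodromy group is the connected group $E_6$ for all $\ell$.

## 1. Introduction

Let $F$ be a number field with absolute Galois group $\Gamma_F$, and let $G$ be an absolutely almost simple $F$-group of exceptional type. Write ${}^LG=G^\vee\rtimes\operatorname{Gal}(K/F)$, where $K$ is the smallest extension over which $G$ becomes an inner form. Thus $K=F$, except for outer forms of $E_6$, where $K/F$ is quadratic. An *L-homomorphism* is a continuous homomorphism $\Gamma_F\to{}^LG(\overline{\mathbb Q}_\ell)$ compatible with the maps to $\operatorname{Gal}(K/F)$.

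### Previous results

Patrikis [P1] constructed geometric L-homomorphisms with Zariski-dense image for a density one set of primes $\ell$ and a suitably chosen form $G/\mathbb Q$ of each exceptional type. In type $E_6$ his field $K$ is imaginary quadratic. The best other results I know are these.

- Patrikis [P2] extended the theorem to all but finitely many $\ell$. See [FKP] for more general lifting theorems.
- For $G^\vee$ adjoint of type $G_2$, $E_7$ or $E_8$, Yun [Y1] treats every $\ell$, and his representations come from geometry. For $G_2$ see also [DR].
- Boxer, Calegari, Emerton, Levin, Madapusi Pera and Patrikis [BCE+] constructed, over every CM field, compatible systems with monodromy $E_6$ for all $\ell$. These occur in cohomology, but a motive is obtained only over a further extension.
- Krämer, Litt and Maculan [KLM] constructed $E_6$-local systems from complex cubic threefolds and characters of sufficiently large order. These specialize to motives over unspecified number fields.
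- Guralnick, Lübeck and Yu [GLY] found a rigid $F_4$-local system, which is motivic over $\mathbb C$ by Færgeman's preprint [Fæ]. Yun remarks in [Y2] that $F_4$ can be realized by a motive over $\mathbb Q$; I know of no written proof.

The deformation-theoretic and automorphic methods need complex conjugation to act as a split Cartan involution. In type $E_6$ this involution is outer [P1, §4.5]. As far as I know, no geometric representation of $\Gamma_{\mathbb Q}$ with dense image in the connected group $E_6$ was known for any $\ell$. The same holds for ${}^LG$ when $K$ is real quadratic.

### Results

A *surface motive* over $F$ is a pair $M=(X,e)$. Here $X$ is a smooth projective surface over $F$, and $e$ is an algebraic correspondence over $F$, with rational coefficients, that acts on cohomology as a projector onto a subspace of $H^2$. The representations $M_\ell=eH^2(X_{\overline F},\mathbb Q_\ell(1))$ are geometric in the sense of Fontaine–Mazur. They form a compatible system with rational Frobenius polynomials.

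**Theorem A.** *Let $F$ be any number field and $G$ any adjoint $F$-group of type $F_4$ or $E_6$, so that $G^\vee$ is simply connected. Let ${}^LG$ act through its representation $\mathbf{26}$, respectively $\mathbf{27}\oplus\mathbf{27}^*$.*

1. *Let $\mathcal P$ be a nonempty finite set of primes. There are infinitely many surface motives $M$ over $F$ such that each $M_\ell\otimes\overline{\mathbb Q}_\ell$ is given by an L-homomorphism $\rho_\ell:\Gamma_F\to{}^LG(\overline{\mathbb Q}_\ell)$, and $\rho_\ell$ has Zariski-dense image for all $\ell\in\mathcal P$.*
2. *In type $E_6$, suppose that $K=F$ or that $\sqrt5\notin K(\sqrt{-1})$. Then $M$ can be chosen so that $\rho_\ell$ has Zariski-dense image for every prime $\ell$.*

For $F=K=\mathbb Q$, the motive in (2) has rank $27$ over its coefficient field $\mathbb Q(\sqrt{-1})$.

Theorem A removes from Patrikis's theorem the restrictions on the prime, the form and the base field.

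**Corollary B.** *Let $G$ be an absolutely almost simple group of exceptional type over a number field $F$, other than an adjoint group of type $E_7$. For every prime $\ell$ there is a geometric L-homomorphism $\Gamma_F\to{}^LG(\overline{\mathbb Q}_\ell)$ with Zariski-dense image.*

*Proof.* In types $F_4$ and $E_6$, use Theorem A and divide by the centre of $G^\vee$ if necessary. In the other types $G^\vee$ is adjoint, and we restrict Yun's representations [Y1] to $\Gamma_F$. ∎

Malle [Ma] realized finite groups of type $E_6$ over $\mathbb Q$ under congruence conditions modulo $19$. We obtain new cases.

**Theorem C.** *For all sufficiently large primes $p$, the simple group $E_6(p)$ is the Galois group of a regular extension of $\mathbb Q(x)$ if $p\not\equiv11\pmod{12}$. The same holds for ${}^2E_6(p)$ if $p\not\equiv1\pmod{12}$.*

We do not treat simply connected $E_7$ as a dual group; the examples of [P1] are also adjoint. We do not prove Theorem A(2) for $F_4$. Unlike those of [P1], our representations are not Hodge–Tate regular.

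### Method

Projecting a cubic surface from one of its points gives a plane quartic as branch curve. We move the point along a nodal plane section and pull back by a cyclic cover. An affine Artin group acts on the cohomology of the resulting surface, and the braid relations force its generators to be root elements of $E_6$.

Several ingredients come from elsewhere. The torus of moduli in §2 is Looijenga's [Lo]. Twisting by a character of finite order is also the starting point of [KLM]. Descent by exchanging two branch points appears in [Ka]. The operators $N_i$ of §4 satisfy the relations of the electrical Lie algebras of [LPy], in the form found in [BGG]; compare [DP]. Using ramification to force large monodromy, as in §6, follows [P1] and [Y1].

## 2. The surfaces

Let $\mathrm{Pic}=\bigoplus_{a=0}^6\mathbb ZL_a$ be the Picard lattice of the plane blown up at six points, with canonical class $\kappa=-3L_0+L_1+\dots+L_6$. Then $P=\mathrm{Pic}/\mathbb Z\kappa$ is the weight lattice of $E_6$. Give it the positive definite form for which roots have norm $2$, and let $W$ be the Weyl group.

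The classes of the lines form the set $\Lambda\subset P$ of weights of a $27$-dimensional representation. We have $(\lambda,\alpha)\in\{0,\pm1\}$ for $\lambda\in\Lambda$ and $\alpha$ a root. The difference of two distinct elements of $\Lambda$ has norm $2$ or $4$.

Over $\mathbb Q$, put $\mathbb T=\operatorname{Hom}(P,\mathbb G_m)$ and
$$B=\{t\in\mathbb T:\alpha(t)\ne1\text{ for all roots }\alpha\},\qquad B^\circ=\{t\in B:\text{the 27 values }\lambda(t)\text{ are distinct}\}.$$
The group $W$ acts freely on $B$. Let $W\times\langle\sigma\rangle$ act on $B\times\mathbb P^1$ by $w(t,c)=(wt,c)$ and $\sigma(t,c)=(t^{-1},c^{-1})$.

**Lemma 2.1.** *There are a $W\times\langle\sigma\rangle$-equivariant family $S\to B$ of smooth cubic surfaces and an equivariant $B$-morphism $\iota:B\times\mathbb P^1\to S$ with the following properties.*

- *The map $\iota_t$ normalizes an irreducible nodal plane section $D_t$, with node $\iota_t(0)=\iota_t(\infty)$.*
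- *The line of class $\lambda$ meets $D_t$ only at $\iota_t(\lambda(t))$.*
- *Every smooth complex cubic surface with an irreducible nodal plane section occurs.*

*Proof.* Let $D$ be an irreducible nodal cubic curve, normalized by $\iota$ with $\iota(0)=\iota(\infty)$. The rule $[\iota(c)]\mapsto(1,c)$ identifies $\operatorname{Pic}D$ with $\mathbb Z\times\mathbb G_m$. Consider triples consisting of a smooth cubic surface $S$, a marking $\mathrm{Pic}\cong\operatorname{Pic}S$, and such a parametrized plane section with $-\kappa|_D=(3,1)$. The last condition says that $\iota(1)$ is a flex, and can always be arranged by rescaling $c$.

The second component of restriction to $D$ is a point $t\in\mathbb T$. A line has intersection number $1$ with $D$. It therefore meets $D$ at a single smooth point, which is $\iota(\lambda(t))$.

Contracting $L_1,\dots,L_6$ maps $D$ isomorphically to a plane cubic embedded by the class $(3,t(L_0))$. In suitable, uniquely determined coordinates, this cubic is
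$$c\longmapsto(c:c^2:c^3-t(L_0)),$$
and the blown-up points are $c=t(L_a)$. Three points of this cubic are collinear exactly when their product is $t(L_0)$. Six lie on a conic exactly when their product is $t(L_0)^2$. Hence the six points are in general position exactly when $t\in B$.

These constructions are mutually inverse and work in families. So $B$ is a fine moduli space for the triples. The group $W$ acts by changing the marking, and $\sigma$ acts by replacing $c$ with $c^{-1}$. ∎

For a point $x$ of a smooth cubic surface, let $C_x$ be the branch quartic of the projection from $x$. The blow-up at $x$ is a weak del Pezzo surface of degree $2$. Its $(-2)$-curves are the strict transforms of the lines through $x$, and contracting them gives the double plane branched along $C_x$ [Do, Ch. 8]. Thus $C_x$ is smooth if $x$ is on no line. If $x$ is on exactly one line, then $C_x$ has a single node and so is irreducible.

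Taking $x=\iota_t(c)$ gives an equivariant family of quartics $C\to B\times\mathbb P^1$. It is smooth away from the hypersurfaces $c=\lambda(t)$; in particular it is smooth at $c=0$ and $c=\infty$. Let $\mathcal H$ be its local system of integral first cohomology on the smooth locus.

**Lemma 2.2.**

1. *For $t\in B^\circ(\mathbb C)$, the local monodromy $g$ of $\mathcal H_t$ at $\lambda(t)$ satisfies $\operatorname{rank}(g-1)=1$ and $(g-1)^2=0$.*
2. *The monodromy of $\mathcal H|_{B^\circ\times\{0\}}$ has finite index in $\mathrm{Sp}_6(\mathbb Z)$.*

*Proof.* Part (1) is the Picard–Lefschetz formula for an irreducible curve with one node.

Every smooth plane quartic is some $C_x$, and the tangent plane section at a general point $x$ is irreducible with a node at $x$. So $t\mapsto C_{t,0}$ is a dominant map to $\mathcal M_3$. This gives (2). ∎

For $\chi\in\mathbb C^\times$, let $\mathcal L_\chi$ be the rank one local system on $\mathbb C^\times$ with monodromy $\chi$. For $t\in B^\circ(\mathbb C)$, let $j$ be the inclusion into $\mathbb C^\times$ of the complement of the $27$ *marked points* $\lambda(t)$. Put
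$$\mathcal F_t=j_*\mathcal H_t\otimes\mathcal L_\chi,\qquad V_\chi(t)=H^1(\mathbb C^\times,\Delta^*;\mathcal F_t),$$
where $\Delta^*$ is a small punctured disc around $0$. This defines a $W$-equivariant local system $V_\chi$ on $B^\circ(\mathbb C)$.

For $n\ge2$, let $X_n\to B^\circ$ be the family of projective surfaces obtained by pulling $C$ back along $u\mapsto c=u^n$. The group $\mu_n$ acts on it. Let $\mathcal V_n$ be the part of its relative $H^2(\,\cdot\,,\mathbb Q(1))$ on which $\mu_n$ acts by faithful characters.

**Lemma 2.3.** *We have $\mathcal V_n\otimes\mathbb C\cong\bigoplus V_\chi$, summed over the $\chi$ of order $n$. These $V_\chi$ are semisimple, and cup product identifies $V_{\chi^{-1}}$ with $V_\chi^*$. Each fibre of $\mathcal V_n$ is cut out by an algebraic projector on the minimal resolution of $X_{n,t}$.*

*Proof.* Let $f:C_t\to\mathbb P^1$ be the family of quartics over $t$. The nontrivial eigenspaces of $\mu_n$ on $H^*(X_{n,t},\mathbb C)$ are the groups $H^*_c(\mathbb C^\times,Rf_*\mathbb C\otimes\mathcal L_\chi)$.

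The fibres of $f$ are irreducible, so $R^0f_*\mathbb C$ and $R^2f_*\mathbb C$ are constant and contribute nothing. By Picard–Lefschetz, $R^1f_*\mathbb C=j_*\mathcal H_t\otimes\mathbb C$. The monodromy of $\mathcal F_t$ at $0$ and at $\infty$ is a scalar different from $1$. Hence $H^1_c(\mathbb C^\times,\mathcal F_t)=V_\chi(t)$, which proves the first assertion.

The singularities of $X_{n,t}$ have the form $xy=z^k$. So its rational $H^2$ is the orthogonal complement of the exceptional curves in the $H^2$ of the minimal resolution. This gives the duality. It also gives the projector, since the Künneth projectors of a surface are algebraic.

The resolutions form a smooth projective family over a dense open subset of $B^\circ$. Semisimplicity follows from [De, 4.2.6]. ∎

The next two sections prove the following.

**Theorem 2.4.** *If $\chi$ is a root of unity of order at least $3$, the algebraic monodromy group of $V_\chi$ is simply connected of type $E_6$, acting irreducibly in dimension $27$. For $\chi=-1$ it is $F_4$, acting on $\mathbf1\oplus\mathbf{26}$.*

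## 3. The action of the affine Artin group

### Sectors

A *sector* is a set $\Sigma=\{c:|c|\ge r,\ \arg c\in J\}$, where $J$ is a proper closed arc and $0<r<\min_\lambda|\lambda(t)|$. Suppose that disjoint sectors contain all marked points in their interiors. Their complement retracts to $\Delta^*$, so excision gives
$$V_\chi(t)=\bigoplus_\Sigma A_\Sigma\otimes\mathcal L_\chi(\Sigma),\qquad A_\Sigma=H^1(\Sigma,\partial\Sigma;j_*\mathcal H_t).\tag{3.1}$$
The lattice $A_\Sigma$ does not depend on $\chi$.

The boundary $\partial\Sigma$ is contractible. Choose a base point on its inner arc, and let $H$ be the stalk of $\mathcal H_t$ there. Choose standard loops $g_\lambda$ around the marked points in $\Sigma$. Then $A_\Sigma$ is the group of $H$-valued $1$-cocycles $\phi$ on the free group on the $g_\lambda$ such that
$$\phi(g_\lambda)\in(g_\lambda-1)H\cong\mathbb Z .$$
In particular $V_\chi$ has rank $27$.

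When the marked points have distinct arguments, we take each $g_\lambda$ to run along the inner arc and then radially. The coordinates $\phi(g_\lambda)$ then split $A_\Sigma$ into the rank one lattices $A_\lambda$ of thin sectors containing one point each.

**Lemma 3.1.** *Let $t$ move in $B^\circ$ while $\Sigma$ contains exactly two marked points $\lambda(t)$ and $\mu(t)$. Suppose their arguments cross once, with $|\mu(t)|>|\lambda(t)|$ at that moment. Let $u_\lambda,u_\mu$ generate $A_\lambda,A_\mu$ before the crossing, and let $u'_\lambda,u'_\mu$ do so afterwards. Then parallel transport has the form*
$$u_\mu\mapsto\pm u'_\mu,\qquad u_\lambda\mapsto\pm u'_\lambda+m\,u'_\mu\quad(m\in\mathbb Z).$$
*If $g_\lambda$ and $g_\mu$ commute on $H$, transport preserves both coordinates $\phi(g_\lambda)$ and $\phi(g_\mu)$.*

*Proof.* The new standard loops are $g'_\lambda=g_\lambda$ and $g'_\mu=g_\lambda^{\pm1}g_\mu g_\lambda^{\mp1}$. So the sublattice $A_\mu=\{\phi:\phi(g_\lambda)=0\}$ is preserved. The first assertion follows because transport is an isomorphism of lattices.

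Two commuting operators of rank one and square zero have product zero. Indeed, a nonzero product would force their images to coincide, and then the product would vanish. So if $g_\lambda$ and $g_\mu$ commute, each fixes both $\phi(g_\lambda)$ and $\phi(g_\mu)$. The cocycle relation then gives $\phi(g'_\mu)=\phi(g_\mu)$. ∎

### A basis

Write $t=\exp(2\pi\sqrt{-1}\,x)$ with $x\in\mathfrak h=\operatorname{Hom}(P,\mathbb C)$. Let $\alpha_1,\dots,\alpha_6$ be simple roots, $\theta$ the highest root, and $\alpha_0=-\theta$. Put $a_i=\alpha_i$ for $i\ge1$ and $a_0=1+\alpha_0$. The fundamental alcove consists of the real $x$ with all $a_i(x)>0$. For real $x$, all marked points lie on the unit circle.

**Lemma 3.2.** *The local system $V_\chi$ extends to $B(\mathbb C)$. The decomposition (3.1) into $27$ lines labelled by $\Lambda$, together with the lattices $A_\lambda$, is constant over the fundamental alcove.*

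*Proof.* Each component of $B\setminus B^\circ$ is open in a torsion translate of a subtorus. Its points in the compact torus are therefore Zariski dense. Take a general such point $t_1$. No three elements of $\Lambda$ are collinear, so at $t_1$ the marked points collide only in pairs.

At a collision, the hypersurfaces $c=\lambda(t)$ and $c=\mu(t)$ cross normally, and $\mathcal H$ is locally constant on their complement nearby. So $g_\lambda$ and $g_\mu$ commute. The stalks $H$ at the base points of the sectors are constant on a full neighbourhood of $t_1$.

By Lemma 3.1, all coordinates $\phi(g_\lambda)$ are unchanged when $t$ passes the collision on either side. So the monodromy around the component is trivial, and the decompositions on the two sides of a real collision hyperplane agree. ∎

At a general point $x$ of the alcove, let $v_\lambda$ be a generator of $A_\lambda$ tensored with the section of $\mathcal L_\chi$ given by the branch $\log\lambda(t)=2\pi\sqrt{-1}\,\lambda(x)$. This defines a basis $(v_\lambda)$ for all $\chi$ at once, constant over the alcove.

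By equivariance, $V_\chi$ descends to $B(\mathbb C)/W$. The fundamental group of this space is the Artin group of the affine $E_6$ diagram [Ng]. Its $i$-th generator goes to a general point of the wall $a_i=0$, passes it with $\operatorname{Im}a_i>0$, and is closed up by the reflection in that wall.

Let $T_0,\dots,T_6$ be the resulting operators. They satisfy $T_iT_jT_i=T_jT_iT_j$ for adjacent nodes, and they commute otherwise.

An *$i$-edge* is a pair $(\lambda,\mu)$ in $\Lambda$ with $\lambda-\mu=\alpha_i$. The weights on no $i$-edge are those orthogonal to $\alpha_i$.

**Lemma 3.3.** *If $(\lambda,\alpha_i)=0$, then $T_iv_\lambda=\pm v_\lambda$. On an $i$-edge $(\lambda,\mu)$,*
$$T_iv_\mu=b\,v_\lambda,\qquad T_iv_\lambda=m\,v_\lambda+b'v_\mu,\qquad m\in\mathbb Z.$$
*For $i\ne0$ we have $b,b'\in\{\pm1\}$. For $i=0$ we have $b=\pm\chi^{e}$ and $b'=\pm\chi^{-e}$, where $e=\pm1$ is fixed. The signs and the integers $m$ do not depend on $\chi$.*

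*Proof.* At a general point of the wall, $\lambda(t)=\mu(t)$ only if $\lambda-\mu$ is proportional to $\alpha_i$. By the possible norms, this means $\lambda-\mu\in\{0,\pm\alpha_i\}$. Choose fixed disjoint sectors around the single points and the colliding pairs. The reflection acts trivially on $c$, so $T_i$ preserves each summand of (3.1) and acts on it through an automorphism of $A_\Sigma$. This proves the first assertion.

On an edge, $\lambda(t)/\mu(t)=\exp(2\pi\sqrt{-1}\,a_i(x))$. So $\mu(t)$ passes on the outside. Apply Lemma 3.1 and then the reflection, which exchanges the labels $\lambda$ and $\mu$.

For $i\neq0$, the branches of the logarithm used for $v_\lambda$ and $v_\mu$ agree on the wall. For $i=0$ they differ by $2\pi\sqrt{-1}$, which gives the factors $\chi^{\pm e}$. ∎

**Proposition 3.4.** *There is a sign $\epsilon$, independent of $\chi$, such that $m=2\epsilon$ and $bb'=-1$ on every edge, and $T_iv_\lambda=\epsilon v_\lambda$ whenever $(\lambda,\alpha_i)=0$.*

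*Proof.* Let $i,j$ be adjacent. The orbits on $\Lambda$ of the group generated by the two reflections are singletons and triples. After possibly exchanging $i$ and $j$, a triple has basis $v_1,v_2,v_3$ with
$$\begin{aligned}T_iv_1&=mv_1+b'v_2,&T_iv_2&=bv_1,&T_iv_3&=\epsilon v_3,\\ T_jv_1&=\epsilon'v_1,&T_jv_2&=m'v_2+d'v_3,&T_jv_3&=dv_2,\end{aligned}$$
where $\epsilon,\epsilon'$ are signs. Apply the braid relation to $v_3$, $v_2$ and $v_1$ in turn, and compare the coefficients of $v_1$. We get
$$\epsilon=\epsilon',\qquad m=m',\qquad m(m\epsilon+bb'-1)=0.\tag{3.2}$$

*The integer $m$ is the same on all edges.* Suppose $j\ne0$ is not adjacent to $0$, and a $0$-edge $(\lambda,\mu)$ has $(\lambda,\alpha_j)=-1$. Then $T_j$ maps its plane onto the plane of $(\lambda+\alpha_j,\mu+\alpha_j)$ and commutes with $T_0$. So the traces $m$ on the two planes agree. These nodes $j$ generate a Weyl group of type $A_5$, which is transitive on the six $0$-edges. Thus all $0$-edges have the same $m$.

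For adjacent $i,j$, every $j$-edge lies in a triple with an $i$-edge. The claim now follows from (3.2) and the connectedness of the diagram.

*The integer $m$ is nonzero.* Otherwise, for $\chi=1$, all $T_i$ would be signed permutation matrices, and $V_1$ would have finite monodromy. Consider the exact sequence
$$H^0(\mathbb C^\times,\mathcal F_t)\to H^0(\Delta^*,\mathcal F_t)\to V_1(t).$$
The first map is not surjective, by Lemma 2.2(1). So there is a nonzero map of local systems $\mathcal H|_{B^\circ\times\{0\}}\otimes\mathbb C\to V_1$. By Lemma 2.2(2), its source is irreducible with infinite monodromy. This is a contradiction.

Since $bb'=\pm1$, equation (3.2) now gives $bb'=-1$ and $m=2\epsilon$ on every triple, hence on every edge. It also shows that each sign occurring in a triple equals $m/2$.

On a singleton orbit, the braid relation says that the signs of $T_i$ and $T_j$ agree. Given $\lambda$ orthogonal to $\alpha_i$, follow the diagram from $i$ to a nearest node not orthogonal to $\lambda$. The last step puts $\lambda$ in a triple, so its sign is $m/2$ as well. ∎

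## 4. Proof of Theorem 2.4

Let $V$ be the fibre of $V_\chi$ over the alcove, graded by $\Lambda$. Put $h_iv_\lambda=(\lambda,\alpha_i)v_\lambda$. On each $i$-edge put $e_iv_\mu=\epsilon bv_\lambda$ and $f_iv_\lambda=-\epsilon b'v_\mu$, and let $e_i,f_i$ kill the other basis vectors. Proposition 3.4 gives
$$\epsilon T_i=1+N_i,\qquad N_i=h_i+e_i-f_i,\qquad N_i^2=0,\qquad[e_i,f_i]=h_i.$$

The group $\pi_1(B(\mathbb C))$ has finite index in the Artin group and consists of words of even length. The Zariski closure of the group generated by the unipotent elements $1+N_i$ is connected. It is therefore the algebraic monodromy group of $V_\chi$. Its Lie algebra $\mathfrak l$ is generated by $N_0,\dots,N_6$.

**Step 1: $\mathfrak l$ lies in a Lie algebra of type $E_6$.** For distinct nonadjacent $i,j$, the weight components of $[N_i,N_j]=0$ give $[e_i,e_j]=[e_i,f_j]=[f_i,f_j]=0$.

For adjacent $i,j$, the operators $[e_i,f_j]$, $[e_i,[e_i,e_j]]$ and $[f_i,[f_i,f_j]]$ have weights of norm $6$. Such weights do not occur in $\operatorname{End}V$, so these operators vanish.

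By Serre's presentation, the $e_i,f_i,h_i$ with $1\le i\le6$ generate a Lie algebra $\mathfrak g$ of type $E_6$, and $V$ is its irreducible representation with weights $\Lambda$.

The operator $e_0$ has weight $-\theta$ and commutes with $f_1,\dots,f_6$. It is therefore a lowest weight vector of an adjoint summand of $\operatorname{End}V=\mathbf1\oplus\mathbf{78}\oplus\mathbf{650}$. So $e_0\in\mathfrak g$, and likewise $f_0\in\mathfrak g$. Hence $\mathfrak l\subset\mathfrak g$.

**Step 2: the subalgebra $\mathfrak l'$ generated by $N_1,\dots,N_6$.** Grade $\mathfrak g$ by height. A Lie monomial of length $k$ in $N_1,\dots,N_6$ equals the same monomial in $e_1,\dots,e_6$, plus terms of height less than $k$. There are $36$ positive roots, so $\dim\mathfrak l'\ge36$.

There is a basis $(w_\lambda)$ of weight vectors with
$$e_iw_\mu=w_\lambda,\qquad f_iw_\lambda=w_\mu\qquad\text{on every $i$-edge, }1\le i\le6.\tag{4.1}$$
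Indeed, these formulas satisfy Serre's relations and define a representation with the same weights as $V$.

A vector $\sum c_\lambda w_\lambda$ is killed by $N_i$ exactly when $c_\lambda=-c_\mu$ on every $i$-edge. The graph formed by the edges with $i\neq0$ is connected and graded by height. So $V^{\mathfrak l'}$ is a line, spanned by a vector with all coordinates nonzero.

In the basis $(v_\lambda)$ this line does not depend on $\chi$, whereas $e_0$ is proportional to $\chi^{e}$. So $N_0$ kills the line for at most one value of $\chi$. Therefore
$$\dim V^{\mathfrak l}\le1,\quad\text{with equality for at most one }\chi.\tag{4.2}$$

**Step 3: $\mathfrak l$ is simple.** From now on $\chi\ne1$ is a root of unity. By Lemma 2.3 the monodromy group is reductive. It is generated by unipotent subgroups, so it is semisimple.

Each $N_i$ is a nonzero nilpotent element of a root $\mathfrak{sl}_2$, so it is conjugate to a root vector. Hence $[N_i,[N_i,\mathfrak g]]=\mathbb CN_i$.

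By Jacobson–Morozov, the component of $N_i$ in each simple ideal of $\mathfrak l$ lies in $[N_i,[N_i,\mathfrak l]]$. So $N_i$ lies in a single simple ideal. The braid relations make all the $N_i$ conjugate under the connected monodromy group. They therefore lie in the same ideal, and $\mathfrak l$ is simple.

**Step 4: conclusion.** If $\mathfrak l\ne\mathfrak g$, then $\mathfrak l$ has rank at most $6$ and dimension between $36$ and $77$. The table lists all possibilities, with the dimensions up to $27$ of their nontrivial irreducible representations.

| type | $B_4$ | $C_4$ | $D_5$ | $A_6$ | $F_4$ | $B_5$ | $C_5$ | $D_6$ |
|---|---|---|---|---|---|---|---|---|
| dimension | 36 | 36 | 45 | 48 | 52 | 55 | 55 | 66 |
| representations | 9, 16 | 8, 27 | 10, 16 | 7, 21 | 26 | 11 | 10 | 12 |

Suppose $V^{\mathfrak l}=0$. Then $\mathfrak l\neq\mathfrak l'$, so $\dim\mathfrak l>36$. In no remaining column is $27$ a sum of the listed numbers. Thus $\mathfrak l=\mathfrak g$.

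For $\chi=-1$ the representation $V$ is self-dual, so $\mathfrak l\ne\mathfrak g$. Hence $\dim V^{\mathfrak l}=1$. The only ways to obtain $26$ from the table are $26$ for $F_4$ and $10+16$ for $D_5$. The latter representation is not self-dual, so $\mathfrak l$ has type $F_4$.

By (4.2), $V^{\mathfrak l}=0$ for every other $\chi$, and then $\mathfrak l=\mathfrak g$. ∎

## 5. Descent and specialization

We use two standard results.

**(H)** [Se, §10.6] Let $U$ be a nonempty open subset of an affine space over $F$. Let $\rho$ be a continuous representation of $\pi_1(U)$ in a finite product of groups $\mathrm{GL}_N(\mathbb Q_\ell)$. For $t\in U(F)$ outside a thin set, the specialization of $\rho$ at $t$ has the same image as $\rho$. Such $t$ can be chosen to satisfy nonempty open conditions at finitely many places.

**(I)** Take a compatible system of representations of $\Gamma_F$ with rational Frobenius polynomials. Let $G_\ell$ be the algebraic monodromy groups of the semisimplifications. The kernel of $\Gamma_F\to\pi_0(G_\ell)$ is independent of $\ell$ (Serre; see [LP, Prop. 6.14]). So is the semisimple rank of $G_\ell^\circ$ [Hu, Thm. 3.19].

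### The family over $\mathbb Q$

Let $n\in\{2,4,6\}$ and $E=\mathbb Q(\mu_n)$. Let $\omega_E$ be the character of $E/\mathbb Q$; it is trivial for $n=2$ and quadratic otherwise.

The element $-1\in\mu_n$ acts on $\mathcal V_n$ as $-1$. If $\epsilon=-1$, multiply the action of $W$ on $X_n$ by the sign character $W\to\{\pm1\}\subset\mu_n$. With this convention, $T_i=1+N_i$ from now on.

The family $X_n$ descends to $U=B^\circ/W$. The involution $\sigma$ acts on it over $\mathbb Q$, by $u\mapsto u^{-1}$, and inverts $\mu_n$. Shrink $U$ to a $\sigma$-stable dense open subset over which the minimal resolutions form a smooth projective family.

The fundamental characters identify $\mathbb T/W$ with $\mathbb A^6$, and $\sigma$ permutes them. So every quadratic twist of $U$ through $\sigma$ is again open in $\mathbb A^6$.

For $n=2$, the invariant line in $\mathcal V_2$ is a sub-Hodge structure by the theorem of the fixed part [De, 4.1]. By the Lefschetz $(1,1)$ theorem it is spanned in each fibre by a divisor class. The line is Galois-stable, since it is the space of geometric invariants. We replace $\mathcal V_2$ by its orthogonal complement, of rank $26$.

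All the projectors we have used are canonical, so they are defined over the ground field on each twist considered below. Thus the fibre of $\mathcal V_n$ at a rational point is a surface motive.

Let $\mathbb V$ be a Betti fibre of $\mathcal V_n$, with its symmetric cup product. Let $\mathbf G\subset\mathrm O(\mathbb V)$ be the Zariski closure of the geometric monodromy; it is a group over $\mathbb Q$. By §4 it has type $F_4$ for $n=2$. For $n=4,6$ it is simply connected of type $E_6$, and $\mathbb V_{\mathbb C}=V\oplus V^*$ with both summands isotropic.

The arithmetic monodromy on $\mathbb V\otimes\mathbb Q_\ell$ lies in the normalizer $\mathbf N$ of $\mathbf G$ in $\mathrm O(\mathbb V)$. Its image in $\mathbf N/\mathbf G$ factors through $\Gamma_{\mathbb Q}$. We now compute this image.

### The quotient $\mathbf N/\mathbf G$

For $n=2$, Schur's lemma gives $\mathbf N=\mathbf G\times\{\pm1\}$. We obtain a character $\nu_\ell:\Gamma_{\mathbb Q}\to\{\pm1\}$.

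For $n=4,6$, put $I=(\operatorname{Sym}^3\mathbb V)^{\mathbf G}$. Over $\mathbb C$ this is a nondegenerate quadratic plane. Its two isotropic lines are spanned by the cubic invariants of $V$ and of $V^*$.

An element of $\mathbf N$ preserves or exchanges $V$ and $V^*$. If it preserves them, it induces an inner automorphism of $\mathbf G$, so it is an element of $\mathbf G$ times a scalar pair $(z,z^{-1})$. This pair acts on $I$ by $(z^3,z^{-3})$, and it lies in $\mathbf G$ when $z^3=1$. Hence $\mathbf G$ is the kernel of $\mathbf N\to\mathrm O(I)$.

We have $I\otimes\mathbb Q_\ell=H^0(U_{\overline{\mathbb Q}},\operatorname{Sym}^3\mathcal V_{n,\ell})$. The automorphism $\sigma$ acts on $I$ by an isometry $r$ that exchanges the isotropic lines, so $r$ is a reflection. Since $\sigma$ is defined over $\mathbb Q$, the group $\Gamma_{\mathbb Q}$ acts through the centralizer $\{\pm1,\pm r\}$ of $r$.

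An element $\gamma\in\Gamma_{\mathbb Q}$ exchanges the two lines exactly when it inverts $\mu_n$. So there is a character $\nu_\ell:\Gamma_{\mathbb Q}\to\{\pm1\}$ such that $\gamma$ acts on $I\otimes\mathbb Q_\ell$ by
$$\nu_\ell(\gamma)\ \text{ if }\omega_E(\gamma)=1,\qquad\nu_\ell(\gamma)\,r\ \text{ if }\omega_E(\gamma)=-1.\tag{5.1}$$
Twisting the family through $\sigma$ by a character $\eta$ with values in $\{\pm1\}$ replaces $\omega_E$ by $\omega_E\eta$ in (5.1).

**Lemma 5.1.** *In all three cases, $\nu=\nu_\ell$ is independent of $\ell$.*

*Proof.* Twist by $\eta=\omega_E$ over $\mathbb Q$. The arithmetic monodromy then lies in $\mathbf G\times\{\pm1\}$, with second projection $\nu_\ell$. Given two primes, use (H) to choose a rational point with full image at both. For either prime, $\ker\nu_\ell$ is the kernel of the map to the component group of the specialization. Apply (I). ∎

**Lemma 5.2.** *For $n=4,6$, the preimage $\mathbf G^+$ of $\{1,r\}$ in $\mathbf N$ is isomorphic over $\overline{\mathbb Q}$ to $\mathbf G\rtimes\langle\vartheta\rangle$, where $\vartheta$ is the pinned outer involution.*

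*Proof.* There is an isomorphism $\psi:V\to V^*$ that intertwines $g$ with $\vartheta(g)$. The corresponding bilinear form is invariant under $\mathbf G^\vartheta=F_4$. Since $V=\mathbf1\oplus\mathbf{26}$ for this group, the form is symmetric.

So $(v,v^*)\mapsto(\psi^{-1}v^*,\psi v)$ is an involution in $\mathbf N$ that induces $\vartheta$. Its image in $\mathrm O(I)$ is a reflection. Conjugating by a suitable pair $(z,z^{-1})$ makes this reflection equal to $r$. ∎

### Proof of Theorem A(1)

Take $n=2$ in type $F_4$, and $n=4$ or $6$ in type $E_6$. Let $\omega_K$ be the character of $K/F$. Base change the family to $F$. Twist it through $\sigma$ by $\eta=\omega_E\omega_K$, and through $-1\in\mu_n$ by $\nu$. Call the new base $U_\eta$.

By (5.1) and the two lemmas, for every $\ell$ we obtain a homomorphism
$$\pi_1(U_\eta)\longrightarrow{}^LG(\overline{\mathbb Q}_\ell)\tag{5.2}$$
whose projection to $\operatorname{Gal}(K/F)$ is the natural one. Its geometric image is dense in $G^\vee$, so its image is dense in ${}^LG$. Specialize at a point given by (H) for the primes in $\mathcal P$.

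To get infinitely many motives, let $\Pi$ be the image of (5.2) for one $\ell\in\mathcal P$. Choose a finite quotient $\overline\Pi$ in which the geometric image is nontrivial. By Hilbert irreducibility, the specializations above give infinitely many distinct $\overline\Pi$-extensions of $F$. A single representation accounts for only finitely many of them, because $\Pi$ is topologically finitely generated. ∎

### Proof of Theorem C

Take $F=K=\mathbb Q$ and $n=4$ or $6$. Integral cohomology gives a lattice in $\mathbb V$, and hence a model of $\mathbf G$ over $\mathbb Z$. For $\ell=p$, the representation (5.2) takes values in $\mathbf G(\mathbb Z_p)$.

The topological monodromy group is finitely generated and Zariski dense in the simply connected, absolutely almost simple group $\mathbf G$. By strong approximation [MVW], it surjects onto $\mathbf G(\mathbb F_p)$ for almost all $p$. So $\mathbf G(\mathbb F_p)$ is the group of a geometrically connected Galois cover of the rational variety $U_\eta$. Restricting to a general line gives a regular extension of $\mathbb Q(x)$.

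The representations $V$ and $V^*$ are defined over $E$ and are exchanged by $\operatorname{Gal}(E/\mathbb Q)$. So for large $p$, the simple quotient of $\mathbf G(\mathbb F_p)$ is $E_6(p)$ if $p$ splits in $E$, and ${}^2E_6(p)$ if $p$ is inert. Now use both $E=\mathbb Q(\sqrt{-1})$ and $E=\mathbb Q(\sqrt{-3})$. ∎

## 6. All primes at once

We prove Theorem A(2). Take $n=4$ and $\chi=\sqrt{-1}$, and view $\mathbf G_{\mathbb C}$ inside $\mathrm{GL}(V)$. Result (I) will leave only two proper subgroups to exclude. We exclude both by prescribing tame ramification.

### A degeneration

Let $\varpi$ be the highest weight in $\Lambda$, and identify roots with coroots. The cocharacter $\xi=3\varpi$ takes the values $-2,1,4$ on $10,16,1$ elements of $\Lambda$ respectively. Write $V=V_{10}\oplus V_{16}\oplus V_{1}$ accordingly.

The roots orthogonal to $\xi$ form a system of type $D_5$, and the other roots have $\alpha(\xi)=\pm3$. Choose standard coordinates $y_1,\dots,y_5$ on $\xi^\perp$. Number the simple roots so that
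$$\alpha_a=y_a-y_{a+1}\quad(a\le4),\qquad\alpha_5=y_4+y_5.$$

Let $\xi_a$ be twice the $a$-th coordinate vector of $\xi^\perp$; it is a cocharacter of $\mathbb T$. With $\zeta$ a primitive fifth root of unity, put
$$t(s)=\xi(s)\prod_{a=1}^5\xi_a\bigl(1+s+\zeta^as^{6/5}\bigr).$$
Galois conjugation over $\mathbb Q(s)$ changes $t(s)$ by an element of $S_5\subset W$. So its image in $\mathbb T/W$ is a point $\gamma_0\in(B/W)(\mathbb Q(s))$. Let $g\in\mathbf G(\mathbb C)$ be the monodromy along $\gamma_0$ around $s=0$.

**Lemma 6.1.** *Let $q$ be an odd integer with $q\equiv\pm2\pmod5$, and let $\varphi\in\mathbf G(\mathbb C)$ satisfy $\varphi g\varphi^{-1}=g^q$. Then every semisimple element of $\mathbf G(\mathbb C)$ that commutes with $g$ and $\varphi$ centralizes a subalgebra $\mathfrak{so}_8\subset\mathfrak g$.*

*Proof.* *Factoring the loop.* For small $s$, the loop lies in the image of the region
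$$\{z\xi+y:\ \operatorname{Im}z\gg0,\ y\in\xi^\perp\text{ small and regular for }D_5\}$$
modulo $\mathbb Z\xi\times W(D_5)$. The fundamental group of this quotient is the product of $\mathbb Z$ and the Artin group of $D_5$.

Join the region to the alcove by moving $z$ vertically to $1/6$. Then the second factor acts through $T_1,\dots,T_5$. The generator $z\mapsto z+1$ of the first factor acts by an operator $Y$ that commutes with them.

Up to homotopy, the $y$-component of our loop is $y_a=s(1+\zeta^as^{1/5})$. This is the product of the full rotation of $\xi^\perp$ and the braid that rotates five points near $1$ through $2\pi/5$. The full rotation is the eighth power of a Coxeter word [BS]. The second braid is conjugate to the Coxeter word of $A_4$. So after conjugation,
$$g=YZR,\qquad R=T_1T_2T_3T_4,\qquad Z=(RT_5)^8,$$
and the three factors commute.

*The factor $Y$.* Represent $Y$ by a path $x+z\xi$, with $x$ general in the alcove and $z$ going from $0$ to $1$ in the upper half-plane. Marked points with equal values of $\lambda(\xi)$ rotate rigidly together. When two other points pass each other, the one with the smaller value of $\lambda(\xi)$ is on the outside. Lemma 3.1 gives
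$$Yv_\lambda\in\pm\chi^{\pm\lambda(\xi)}v_\lambda+\sum_{\mu(\xi)<\lambda(\xi)}\mathbb Cv_\mu .$$

So $Y$ lies in the parabolic subgroup that stabilizes $V_{10}\subset V_{10}\oplus V_{16}$. Moreover $Y^2$ is congruent to $\xi(-1)$ modulo the unipotent radical, and $Y^2$ is the identity on $V_{10}$.

The semisimple part $\tau$ of $Y^2$ is therefore conjugate to $\xi(-1)$ inside this parabolic. The centralizer of $\tau$ in $\mathbf G$ is a Levi factor of the parabolic. It preserves $V_{10}$, and its derived Lie algebra acts there as $\mathfrak{so}_{10}$.

*The factors $R$ and $Z$.* Let $p_{\pm a}$ be the vectors of the basis (4.1) of $V_{10}$ with $D_5$-weights $\pm y_a$. On each edge, $T_iw_\mu=w_\lambda$ and $T_iw_\lambda=2w_\lambda-w_\mu$. So $R$ acts by
$$p_a\mapsto2p_1-p_{a+1},\quad p_{-a}\mapsto p_{-a-1}\quad(a\le4),\qquad p_5\mapsto p_1,$$
$$p_{-5}\mapsto p_{-1}-2p_{-2}+2p_{-3}-2p_{-4}+2p_{-5}.$$
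On each of the two five-dimensional blocks its characteristic polynomial is $(x-1)\Phi_{10}(x)$. Since $R$ lies in the subgroup $\mathrm{SL}_5$, it has order $10$. Thus $R^2$ has order $5$, and each of its five eigenspaces on $V_{10}$ is a plane.

Next, $RT_5$ acts by
$$p_{-1}\mapsto p_{-2}\mapsto p_{-3}\mapsto p_{-4}\mapsto p_1,\qquad p_a\mapsto2p_1-p_{a+1}\ \ (a\le3),\qquad p_{\pm5}\mapsto2p_1-p_{\mp5},$$
$$p_4\mapsto4p_1-2(p_5+p_{-5})+2p_{-4}-2p_{-3}+2p_{-2}-p_{-1}.$$
It fixes $p_5-p_{-5}$. The vector $p_{-1}$ generates a complementary cyclic subspace of dimension $9$, with minimal polynomial
$$x^9-x^8+2x^5-2x^4+x-1=(x-1)(x^4+1)^2.$$
So $Z$ is unipotent on $V_{10}$, and $Z-1$ has rank $4$ there. Since $Z\in\mathrm{Spin}_{10}$, the element $Z^2$ is unipotent on $V$.

As its rank exceeds $2$, the operator $Z-1$ is nonzero on an eigenplane of $R^2$ with eigenvalue different from $1$. Both matrices are rational, so it is nonzero on all four such planes.

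*Conclusion.* The semisimple part of $g^2$ is $\tau R^2$, and its unipotent part acts on $V_{10}$ as $Z^2$. The hypothesis on $\varphi$ implies that $\varphi$ commutes with $\tau$ and conjugates $R^2$ to $R^{2q}$. So $\varphi$ preserves $V_{10}$ and permutes the four nontrivial eigenplanes transitively.

Let $k$ be a semisimple element commuting with $g$ and $\varphi$. It commutes with $\tau$ and $R^2$, so it preserves all five planes. On each nontrivial eigenplane it commutes with a nontrivial unipotent operator, so it is a scalar there. The four scalars agree because $k$ commutes with $\varphi$.

Thus $k$ is scalar on a nondegenerate eight-dimensional subspace of $V_{10}$ and preserves its orthogonal complement. It therefore centralizes the corresponding $\mathfrak{so}_8\subset\mathfrak{so}_{10}$. ∎

### Proof of Theorem A(2)

If $K=F$, it suffices to treat $F=\mathbb Q$ and then base change, because $E_6$ is connected. So we may assume that $F'=K(\sqrt{-1})$ does not contain $\sqrt5$. The twist $\eta$ is trivial over $F'$.

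*A curve.* By (H), choose $t_0\in U_\eta(F)$ at which the $2$-adic representation (5.2) has full image. Let $s_0\ne0$ be a primitive element of $F'/F$.

Since $U_\eta$ is open in affine space, weak approximation in $F(s)$ gives a rational map $\gamma:\mathbb A^1_F\dashrightarrow U_\eta$ with two properties. First, $\gamma(0)=t_0$. Second, its Laurent expansion at $s_0$ agrees with $\gamma_0(s-s_0)$ to as high an order as we wish.

If this order is high enough, linear interpolation between the two small loops avoids the discriminant of $\mathbb T/W$. So the geometric local monodromy along $\gamma$ at $s_0$ is conjugate to $g$.

Let $U'\subset\mathbb A^1_F$ be the open set on which $\gamma$ maps to $U_\eta$. Since $\gamma(0)=t_0$, the $2$-adic image of $\pi_1(U')$ is dense in ${}^LG$.

*A point.* For some integer $N$, the smooth projective family of surfaces over $U'$ spreads out over the complement in $\mathbb P^1_{\mathcal O_F[1/N]}$ of a divisor that is finite étale over $\mathcal O_F[1/N]$. The integer $N$ does not depend on $\ell$.

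By Chebotarev, choose two places $v_1,v_2$ of $F$ that split completely in $F'$ and are inert in $F(\sqrt5)$. Take their residue characteristics to be distinct and prime to $10N$, with $s_0$ integral at both. Their residue cardinalities $q_j$ are odd and congruent to $\pm2$ modulo $5$.

Fix embeddings $F'\subset F_{v_j}$. By (H), choose $a\in U'(F)$ with full $2$-adic image and with $v_j(a-s_0)=1$ for $j=1,2$. Let $M$ be the motive at $\gamma(a)$, and $\rho_\ell$ its L-homomorphisms.

*Inertia.* Fix a prime $\ell$, and choose $j$ with $v_j\nmid\ell$. Consider the strict henselization of the arithmetic surface at the common reduction of $a$ and $s_0$, and remove the divisor $s=s_0$. By Abhyankar's lemma [SGA1, XIII.5], the connected finite étale covers of this scheme are obtained by extracting roots of $s-s_0$ of order prime to $q_j$.

Geometric inertia at $s_0$ surjects onto its fundamental group. So does inertia at $v_j$, because $a-s_0$ is a uniformizer. Hence $\rho_\ell$ is tamely ramified at $v_j$, and its inertia image is topologically generated by a conjugate of $g$.

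The place $v_j$ splits in $K$. So after conjugation, $\rho_\ell(\Gamma_K)$ contains $g$ and a Frobenius element $\varphi$ with $\varphi g\varphi^{-1}=g^{q_j}$.

*The monodromy group.* Let $G_\ell\subset\mathbf G$ be the Zariski closure of $\rho_\ell(\Gamma_K)$, and identify $\overline{\mathbb Q}_\ell$ with $\mathbb C$. At the prime $2$ this closure is all of $\mathbf G$. By (I), $G_\ell$ is connected and its reductive quotient has semisimple rank $6$.

So $G_\ell$ lies in no proper parabolic subgroup. By Borel–Tits it is reductive, hence semisimple of rank $6$. If it were proper, Borel–de Siebenthal theory would make it the centralizer of a semisimple element, of type $A_5A_1$ or $A_2^3$.

By Lemma 6.1, its Lie algebra would then contain $\mathfrak{so}_8$. This is impossible, since $\mathfrak{so}_8$ has no nontrivial representation of dimension at most $6$. Hence $G_\ell=\mathbf G$, and $\rho_\ell$ has dense image in ${}^LG$ for every $\ell$. ∎

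## References

- [BCE+] G. Boxer, F. Calegari, M. Emerton, B. Levin, K. Madapusi Pera, S. Patrikis, *Compatible systems of Galois representations associated to the exceptional group $E_6$*, Forum Math. Sigma 7 (2019).
- [BGG] A. Berenstein, A. Gainutdinov, V. Gorbounov, *Generalized electrical Lie algebras*, preprint (2024).
- [BS] E. Brieskorn, K. Saito, *Artin-Gruppen und Coxeter-Gruppen*, Invent. Math. 17 (1972).
- [De] P. Deligne, *Théorie de Hodge II*, Publ. Math. IHÉS 40 (1971).
- [Do] I. Dolgachev, *Classical Algebraic Geometry*, Cambridge, 2012.
- [DP] J. Draisma, J. in 't panhuis, *Constructing simply laced Lie algebras from extremal elements*, Algebra Number Theory 2 (2008).
- [DR] M. Dettweiler, S. Reiter, *Rigid local systems and motives of type $G_2$*, Compos. Math. 146 (2010).
- [Fæ] J. Færgeman, *Motivic realization of rigid $G$-local systems on curves and tamely ramified geometric Langlands*, arXiv:2405.18268.
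- [FKP] N. Fakhruddin, C. Khare, S. Patrikis, *Relative deformation theory, relative Selmer groups, and lifting irreducible Galois representations*, Duke Math. J. 170 (2021).
- [GLY] R. Guralnick, F. Lübeck, J. Yu, *Rational rigidity for $F_4(p)$*, Adv. Math. 302 (2016).
- [Hu] C. Y. Hui, *Monodromy of Galois representations and equal-rank subalgebra equivalence*, Math. Res. Lett. 20 (2013).
- [Ka] N. Katz, *A note on Galois representations with big image*, Enseign. Math. 65 (2019).
- [KLM] T. Krämer, D. Litt, M. Maculan, *$E_6$-local systems from cubic threefolds*, arXiv:2604.20970.
- [Lo] E. Looijenga, *Cohomology of $\mathcal M_3$ and $\mathcal M_3^1$*, Contemp. Math. 150 (1993).
- [LP] M. Larsen, R. Pink, *On $\ell$-independence of algebraic monodromy groups in compatible systems of representations*, Invent. Math. 107 (1992).
- [LPy] T. Lam, P. Pylyavskyy, *Electrical networks and Lie theory*, Algebra Number Theory 9 (2015).
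- [Ma] G. Malle, *Exceptional groups of Lie type as Galois groups*, J. reine angew. Math. 392 (1988).
- [MVW] C. Matthews, L. Vaserstein, B. Weisfeiler, *Congruence properties of Zariski-dense subgroups I*, Proc. London Math. Soc. 48 (1984).
- [Ng] Nguyễn Việt Dũng, *The fundamental groups of the spaces of regular orbits of the affine Weyl groups*, Topology 22 (1983).
- [P1] S. Patrikis, *Deformations of Galois representations and exceptional monodromy*, Invent. Math. 205 (2016); arXiv:1507.01294.
- [P2] S. Patrikis, *Deformations of Galois representations and exceptional monodromy, II: raising the level*, Math. Ann. 368 (2017).
- [Se] J.-P. Serre, *Lectures on the Mordell–Weil Theorem*, Vieweg, 1989.
- [SGA1] A. Grothendieck, *Revêtements étales et groupe fondamental*, Lecture Notes in Math. 224.
- [Y1] Z. Yun, *Motives with exceptional Galois groups and the inverse Galois problem*, Invent. Math. 196 (2014).
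- [Y2] Z. Yun, *Rigidity in automorphic representations and local systems*, arXiv:1405.3035.
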